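\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{paralist}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Metric characterizations of UMD spaces]{Newtonian potentials and metric characterizations of UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize UMD spaces by distances alone, which solves a problem in the Ribe program recorded by Ostrovskii. The first part turns the $L^p$ estimate for Newtonian potentials into a Poincar\'e inequality on finite grids. In a Banach space its best constant equals the UMD constant up to an absolute additive error, and for $p=2$ it holds in every Hadamard space. The second part characterizes the UMD property by Lipschitz maps on a single graph, the Cayley graph of $\Z\wr\Z$. We also prove that no characterization by test spaces exists.
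\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real Banach space and let $1<p<\infty$. By $\beta_p(X)$ we denote the least $C\in[0,\infty]$ such that $\|\sum\varepsilon_kd_k\|_{L^p}\leq C\|\sum d_k\|_{L^p}$ for all finite $X$-valued martingale difference sequences $(d_k)$ and all signs $\varepsilon_k$. The space $X$ has the \emph{UMD property} if $\beta_p(X)<\infty$; this does not depend on $p$. A map $f$ between metric spaces has \emph{distortion} at most $D$ if $s\,d(x,y)\leq d(f(x),f(y))\leq Ds\,d(x,y)$ for some $s>0$ and all $x,y$. A \emph{metric characterization} of a class of Banach spaces is an explicit condition which refers only to distances and which a Banach space satisfies precisely when it belongs to the class.\\

By a theorem of Ribe \cite{Ribe}, the local properties of a Banach space are determined by its metric. The search for the corresponding metric characterizations is known as the Ribe program, see \cite{NaorRibe}. It has been carried out for superreflexivity \cite{BourgainTrees} (see also \cite{OpenAI}), for type \cite{BMW,MNtype,IVV}, for cotype \cite{MNcotype} and for uniform convexity of power type \cite{MNconvex}. The case of the UMD property is posed as Problem~1.5 in Ostrovskii's survey \cite{Ostrovskii}, and to our knowledge it has remained open. The classical characterizations, by biconvex functions \cite{Burkholder81} and by singular integrals \cite{Burkholder83,BourgainUMD,GMS}, all use the linear structure. We give two solutions of this problem.

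Our starting point is an idea of Arendt, Bernhard and Kreuter \cite[Theorem 4.3]{ABK}. Let $\Phi$ be the fundamental solution of the Laplace equation. They observed that an $L^p$ estimate for $g\mapsto D_{jk}(\Phi\ast g)$ on one bounded open set already forces the UMD property. The reason is that this operator commutes with dilations, so that the estimate extends to the whole space, where a theorem of Geiss, Montgomery-Smith and Saksman \cite{GMS} applies. The same argument allows us to replace the open set by finitely many lattice points and the kernel by an integer matrix. The rows of such a matrix can be read as displacements in a grid.

Let $\Phi(\xi)=\frac1{2\pi}\log|\xi|$ on $\R^2$ and put
\begin{align*}
K(\xi):=2D_{12}\Phi(\xi)=-\frac{2\xi_1\xi_2}{\pi|\xi|^4}\quad(\xi\neq0),\qquad K(0):=0.
\end{align*}
We write $[t]:=\lfloor t+\frac12\rfloor$. For $a\in I_n:=\{1,\ldots,n\}^2$ let $e_a\in\Z^{I_n}$ be the unit vector and define $h_a\in\Z^{I_n}$ by
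\begin{align*}
h_a(b):=\Big[K\Big(\frac{a-b}{n}\Big)\Big]\quad(b\in I_n).
\end{align*}
If $I$ is a finite set, $v\in\Z^I$ and $f$ maps a grid $Q=\{1,\ldots,R\}^I$ into a metric space $M$, we put
\begin{align*}
\En_p(f,v):=\sum_{x\in Q\cap(Q-v)}d(f(x+v),f(x))^p.
\end{align*}
The \emph{metric UMD constant} $\mu_p(M)$ is the least $C\in[0,\infty]$ such that
\begin{align}\label{metric UMD}
\sum_{a\in I_n}\En_p(f,h_a)\leq C^pn^{2p}\sum_{a\in I_n}\En_p(f,e_a)
\end{align}
for all $n,R\in\N$ and all $f:\{1,\ldots,R\}^{I_n}\rightarrow M$. The triangle inequality alone gives \eqref{metric UMD} with $C$ of order $\log n$. If $M$ embeds into $M'$ with distortion $D$, then $\mu_p(M)\leq D\mu_p(M')$. A complete CAT(0) space is called a \emph{Hadamard space}. We can now state the first characterization.

\begin{theorem}\label{grid theorem}
There is an absolute constant $c$ with the following properties.
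\begin{compactenum}[(a)]
\item For every Banach space $X$ and every $1<p<\infty$,
\begin{align*}
\beta_p(X)-c\leq\mu_p(X)\leq\beta_p(X)+c.
\end{align*}
In particular, $X$ has the UMD property if and only if $\mu_p(X)<\infty$.
\item Every Hadamard space $M$ satisfies $\mu_2(M)\leq1+c$.
\end{compactenum}
\end{theorem}

Part (b) shows that the invariant reaches beyond subsets of UMD spaces. For instance, it is finite for the infinite binary tree, which by \cite{BourgainTrees} has no bi-Lipschitz embedding into a superreflexive space, and hence none into a UMD space. Theorem \ref{grid theorem} is proved in Sections \ref{grids} and \ref{potentials}.\\

The second characterization, proved in Sections \ref{conjugate} and \ref{lamplighter}, involves one fixed graph and neither averages nor an exponent. The \emph{lamplighter group} $\Z\wr\Z$ consists of the pairs $(x,j)$, where $x:\Z\rightarrow\Z$ has finite support and $j\in\Z$, with the product $(x,j)(y,l)=(x+y(\cdot-j),j+l)$. It carries the metric of the $4$-regular Cayley graph in which $(x,j)$ is adjacent to $(x\pm e_j,j)$ and $(x,j\pm1)$. For its role in embedding theory see \cite{NaorPeres}. Let
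\begin{align*}
w_n:=(y_n,0),\qquad y_n(k):=\begin{cases}[n^2/k],&\textnormal{if }0<|k|\leq n,\\0,&\textnormal{otherwise.}\end{cases}
\end{align*}
For every $g\in\Z\wr\Z$ the distance from $g$ to $gw_n$ is $2n^2\log n+O(n^2)$. The UMD spaces turn out to be those into which this logarithm cannot be preserved, even in part, for all $g$ simultaneously.

\begin{theorem}\label{lamplighter theorem}
A Banach space $X$ has the UMD property if and only if there exists $C>0$ such that
\begin{align}\label{collapse}
\inf_{g\in\Z\wr\Z}\|f(gw_n)-f(g)\|\leq Cn^2
\end{align}
for all $n\in\N$ and all $1$-Lipschitz maps $f:\Z\wr\Z\rightarrow X$.
\end{theorem}

One might hope for a characterization by embeddings, like that of superreflexivity by binary trees. Following \cite{Ostrovskii}, a set of metric spaces is a \emph{set of test spaces} for a property if a Banach space fails the property exactly when these metric spaces embed into it with uniformly bounded distortion. Section \ref{test spaces} rules this out.

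\begin{theorem}\label{no test spaces}
The UMD property has no set of test spaces.
\end{theorem}


\section{Integer Matrices on Grids}\label{grids}

This section compares a linear inequality with its metric counterpart. For a real $N\times N$ matrix $A$ let $\|A\|_{p,X}$ be its norm as an operator on $\ell^p(\{1,\ldots,N\},X)$. If $A$ has rows $A_1,\ldots,A_N\in\Z^N$ and $M$ is a metric space, let $\Lambda_p(A,M)$ be the least $C$ such that
\begin{align*}
\sum_{j=1}^N\En_p(f,A_j)\leq C^p\sum_{k=1}^N\En_p(f,e_k)
\end{align*}
for all $R\in\N$ and all $f:\{1,\ldots,R\}^N\rightarrow M$.

We will extend $f$ to a solid cube and apply the linear inequality to the derivative of the extension. This strategy comes from the proof of Bourgain's discretization theorem, in the form given by Giladi, Naor and Schechtman \cite{GNS}. Related smoothing arguments appear in \cite{MNtype,MNcotype}. For Hadamard spaces we need two known results.

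\begin{lemma}[{\cite[Section 2 and Theorem 6.3]{Sturm}}]\label{Hadamard}
Let $M$ be a Hadamard space.
\begin{compactenum}[(a)]
\item For all $x_1,\ldots,x_4\in M$, with $x_5:=x_1$, one has
\begin{align*}
d(x_1,x_3)^2+d(x_2,x_4)^2\leq\sum_{i=1}^4d(x_i,x_{i+1})^2.
\end{align*}
\item Each finitely supported probability measure $\nu$ on $M$ has a barycenter $b(\nu)\in M$, such that $b(\delta_x)=x$ and
\begin{align*}
d(b(\nu),b(\nu'))\leq\int d(x,y)\,d\pi(x,y)
\end{align*}
for every coupling $\pi$ of $\nu$ and $\nu'$.
\end{compactenum}
\end{lemma}

Assertion (b) also holds in a Banach space, with $b(\nu)$ the mean of $\nu$.

\begin{theorem}[{Kirchheim \cite{Kirchheim}}]\label{Kirchheim}
Let $\Omega\subset\R^N$ be open and let $F$ be a Lipschitz map from $\Omega$ into a metric space. For almost every $z\in\Omega$ there is a seminorm $|\cdot|_z$ on $\R^N$ such that
\begin{align*}
d(F(z+v),F(z+w))=|v-w|_z+o(|v|+|w|)\quad(v,w\rightarrow0).
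\end{align*}
\end{theorem}

We will also use the following form of the Jordan--von Neumann theorem. A seminorm which satisfies
\begin{align}\label{parallelogram}
|v+w|^2+|v-w|^2\leq2|v|^2+2|w|^2
\end{align}
for all $v,w$ comes from a semi-inner product. Indeed, substituting $v+w$ and $v-w$ for $v$ and $w$ gives the reverse inequality.

\begin{proposition}\label{linearization}
Let $A$ be an integer $N\times N$ matrix.
\begin{compactenum}[(a)]
\item If $X$ is a Banach space and $1<p<\infty$, then
\begin{align*}
\|A\|_{p,X}\leq\Lambda_p(A,X)\leq\|A\|_{p,X}+2N.
\end{align*}
\item If $M$ is a Hadamard space, then $\Lambda_2(A,M)\leq\|A\|_{2,\R}+2N$.
\end{compactenum}
\end{proposition}

\begin{proof}
Let $u_1,\ldots,u_N\in X$ and $f(x):=\sum_kx_ku_k$. For large $R$ we have
\begin{align*}
\En_p(f,v)=\Big\|\sum_kv_ku_k\Big\|^p\prod_k(R-|v_k|).
\end{align*}
Dividing by $R^N$ and letting $R\rightarrow\infty$ gives the lower bound in (a).

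We prove the two upper bounds together. In case (a) put $M:=X$ and $\alpha:=\|A\|_{p,X}$. In case (b) put $p:=2$ and $\alpha:=\|A\|_{2,\R}$. Let $f:Q=\{1,\ldots,R\}^N\rightarrow M$ and $S:=(\sum_k\En_p(f,e_k))^{1/p}$.

\emph{Step 1: The extension.} Let $\lambda_1,\ldots,\lambda_R$ be the functions on $[\frac12,R+\frac12]$ which satisfy $\lambda_i(j)=\delta_{ij}$, are affine between consecutive integers, and are constant on $[\frac12,1]$ and on $[R,R+\frac12]$. They are nonnegative, their sum is $1$, and each has integral $1$. For $z\in\Omega:=(\frac12,R+\frac12)^N$ and $y\in Q$ put $\lambda_y(z):=\prod_k\lambda_{y_k}(z_k)$, and define
\begin{align*}
F(z):=b\Big(\sum_{y\in Q}\lambda_y(z)\delta_{f(y)}\Big).
\end{align*}
Suppose that $i\leq z_k<z_k+t\leq i+1$ with $1\leq i<R$. Passing from $z$ to $z+te_k$ moves the mass $t\prod_{l\neq k}\lambda_{y_l}(z_l)$ from $f(y)$ to $f(y+e_k)$, for each $y$ with $y_k=i$. Therefore
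\begin{align*}
d(F(z+te_k),F(z))\leq t\sum_{y\in Q,\,y_k=i}d(f(y+e_k),f(y))\prod_{l\neq k}\lambda_{y_l}(z_l).
\end{align*}
For $z_k\leq1$ and for $z_k\geq R$ the map $F$ does not depend on $z_k$. Thus $F$ is Lipschitz. Let $|\cdot|_z$ be the seminorms of Theorem \ref{Kirchheim}. The weights in the last sum add up to $1$, so Jensen's inequality and $\int\lambda_i=1$ yield
\begin{align}\label{energy}
\int_\Omega|e_k|_z^p\,dz\leq\En_p(f,e_k).
\end{align}

\emph{Step 2: The linear inequality.} We claim that for almost all $z\in\Omega$
\begin{align}\label{pointwise}
\sum_j|A_j|_z^p\leq\alpha^p\sum_k|e_k|_z^p.
\end{align}
In case (a) the map $F$ is piecewise polynomial and $|v|_z=\|\sum_kv_kD_kF(z)\|$, so \eqref{pointwise} follows from the definition of $\alpha$. In case (b) we argue as Korevaar and Schoen do in \cite{KS}. Apply Lemma \ref{Hadamard}(a) to the images of $z$, $z+tv$, $z+tv+tw$, $z+tw$, divide by $t^2$ and let $t\rightarrow0$. This gives \eqref{parallelogram} for $|\cdot|_z$. Hence $|v|_z=\|Jv\|$ for a linear map $J$ into a Hilbert space $H$. Since $\|A\|_{2,H}\leq\|A\|_{2,\R}$, the claim follows.

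\emph{Step 3: Integration along segments.} Let $U:=(-\frac12,\frac12)^N$, $v\in\Z^N$ and $x\in Q\cap(Q-v)$. By Fubini's theorem, for almost every $u\in U$ the Lipschitz curve $s\mapsto F(x+u+sv)$ has speed $|v|_{x+u+sv}$ for almost every $s\in[0,1]$. For such $u$,
\begin{align*}
d(F(x+u+v),F(x+u))^p\leq\int_0^1|v|_{x+u+sv}^p\,ds.
\end{align*}
For fixed $s$ the cubes $x+sv+U$, $x\in Q\cap(Q-v)$, are disjoint subsets of $\Omega$. We take $v=A_j$, integrate over $u$ and sum over $x$ and $j$. With \eqref{pointwise} and \eqref{energy} we obtain
\begin{align}\label{main term}
\sum_j\sum_{x\in Q\cap(Q-A_j)}\int_Ud(F(x+u+A_j),F(x+u))^p\,du\leq\alpha^pS^p.
\end{align}

\emph{Step 4: The error.} Choose $x\in Q$ and $u\in U$ uniformly and independently, and then choose $y\in Q$ with probability $\lambda_y(x+u)$. The pairs $(x_k,y_k)$, $k=1,\ldots,N$, are independent. The probability that $(x_k,y_k)=(i,j)$ is $\frac1{8R}$ if $|i-j|=1$ and $0$ if $|i-j|>1$. This law is symmetric, so $y_k$ is uniformly distributed as well. For $x^{(k)}:=(y_1,\ldots,y_k,x_{k+1},\ldots,x_N)$ it follows that
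\begin{align*}
R^N\E\,d(f(x^{(k)}),f(x^{(k-1)}))^p=\tfrac14\En_p(f,e_k).
\end{align*}
Lemma \ref{Hadamard}(b) gives $d(F(x+u),f(x))\leq\sum_y\lambda_y(x+u)d(f(y),f(x))$. By the inequalities of Jensen, Minkowski and H\"older,
\begin{align}\label{error term}
\begin{split}
\Big(\sum_{x\in Q}\int_Ud(F(x+u),f(x))^p\,du\Big)^{1/p}&\leq\big(R^N\E\,d(f(y),f(x))^p\big)^{1/p}\\
&\leq\sum_k\En_p(f,e_k)^{1/p}\leq N^{1-1/p}S.
\end{split}
\end{align}

Finally we go from $f(x)$ to $f(x+A_j)$ by way of $F(x+u)$ and $F(x+u+A_j)$, and take the $L^p$ norm with respect to $(j,x,u)$. The estimates \eqref{main term} and \eqref{error term} give
\begin{equation*}
\Big(\sum_j\En_p(f,A_j)\Big)^{1/p}\leq\alpha S+2N^{1/p}N^{1-1/p}S=(\alpha+2N)S.\qedhere
\end{equation*}
\end{proof}


\section{Newtonian Potentials on the Lattice}\label{potentials}

We now apply Proposition \ref{linearization} to the matrix with rows $h_a$. Let $T$ be the principal value convolution with $K$. For $g\in C_c^\infty(\R^2,\R)$ one has
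\begin{align*}
Tg=2D_{12}(\Phi\ast g).
\end{align*}
The operator $T$ is bounded on $L^p(\R^2,\R)$ for $1<p<\infty$ and commutes with translations and dilations. It acts on the algebraic tensor product $L^p(\R^2,\R)\otimes X$, which we regard as a subspace of $L^p(\R^2,X)$. Up to its sign, $T$ is the imaginary part of the Beurling--Ahlfors transform, whose norm is known exactly.

\begin{theorem}[{\cite[Theorem 1.1]{GMS}}]\label{GMS theorem}
Let $X$ be a Banach space and $1<p<\infty$. The norm of $T$ on $L^p(\R^2,\R)\otimes X$, finite or not, equals $\beta_p(X)$.
\end{theorem}

For $k\in\Z^2$ put $S_k:=k+[0,1)^2$ and
\begin{align*}
\kappa(k):=\int_{S_k}(T1_{S_0})(\xi)\,d\xi,\qquad B_n:=(\kappa(a-b))_{a,b\in I_n}.
\end{align*}

\begin{lemma}\label{kernel}
The sum $c_0:=\sum_{k\in\Z^2}|\kappa(k)-K(k)|$ is finite.
\end{lemma}

\begin{proof}
For $|k|\geq3$ we have $\kappa(k)=\int_{S_0}\int_{S_0}K(k+\xi-\eta)\,d\xi\,d\eta$. Here $|\xi-\eta|\leq\sqrt2\leq|k|/2$. Since $\nabla K$ is homogeneous of degree $-3$, the mean value theorem gives $|\kappa(k)-K(k)|=O(|k|^{-3})$.
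\end{proof}

The next statement is a lattice version of \cite[Theorem 4.3]{ABK} and rests on the same dilation argument.

\begin{proposition}\label{dilation}
For every Banach space $X$ and $1<p<\infty$,
\begin{align*}
\sup_n\|B_n\|_{p,X}=\beta_p(X).
\end{align*}
\end{proposition}

\begin{proof}
Denote the supremum by $\gamma$. For $\varepsilon>0$ let $P_\varepsilon$ be the operator which averages over the squares $\varepsilon S_k$. It is a contraction on $L^p(\R^2,X)$. If $g=\sum_b1_{S_b}\otimes u_b$ is a finite sum, then
\begin{align}\label{compression}
P_1Tg=\sum_b\kappa(a-b)u_b\quad\textnormal{on }S_a.
\end{align}
Together with Theorem \ref{GMS theorem} this shows that $\gamma\leq\beta_p(X)$.

For the converse we may assume that $\gamma<\infty$. Every finite subset of $\Z^2$ lies in a translate of some $I_n$. Hence \eqref{compression} gives $\|P_1TP_1g\|_{L^p}\leq\gamma\|g\|_{L^p}$ for all compactly supported $g\in L^p(\R^2,\R)\otimes X$. We apply this to $g(\varepsilon\,\cdot)$. As $T$ commutes with dilations, a change of variables yields
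\begin{align*}
\|P_\varepsilon TP_\varepsilon g\|_{L^p(\R^2,X)}\leq\gamma\|g\|_{L^p(\R^2,X)}.
\end{align*}
On $L^p(\R^2,\R)$ the operators $P_\varepsilon TP_\varepsilon$ converge strongly to $T$ as $\varepsilon\rightarrow0$. Since $g$ is a finite sum of tensors, we conclude that $\|Tg\|_{L^p}\leq\gamma\|g\|_{L^p}$. Truncating the scalar factors removes the condition on the support. Thus $\beta_p(X)\leq\gamma$ by Theorem \ref{GMS theorem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grid theorem}]
Let $A^{(n)}:=(h_a(b))_{a,b\in I_n}$. This integer matrix has $N=n^2$ rows, and by definition
\begin{align*}
\mu_p(M)=\sup_nn^{-2}\Lambda_p(A^{(n)},M).
\end{align*}
Since $K$ is homogeneous of degree $-2$, we have $|n^{-2}h_a(b)-K(a-b)|\leq\frac12n^{-2}$. By Lemma \ref{kernel}, the absolute values of the entries of $n^{-2}A^{(n)}-B_n$ add up to at most $c_0+\frac12$ in each row and each column. Schur's test, applied to the norms of the vectors, gives
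\begin{align*}
\|n^{-2}A^{(n)}-B_n\|_{p,X}\leq c_0+\tfrac12
\end{align*}
for all $X$ and $p$. Put $c:=c_0+\frac52$. Proposition \ref{linearization}(a) shows that
\begin{align*}
\big|n^{-2}\Lambda_p(A^{(n)},X)-\|B_n\|_{p,X}\big|\leq c,
\end{align*}
and (a) follows from Proposition \ref{dilation}. In the same way Proposition \ref{linearization}(b) gives $\mu_2(M)\leq\beta_2(\R)+c=1+c$ for a Hadamard space $M$.
\end{proof}


\section{Conjugate Functions}\label{conjugate}

We turn to the second part of the paper. Condition \eqref{collapse} controls $f$ at only one pair of points, so it will bound a singular integral at only one point. The purpose of this section is to show that such a bound suffices.

Let $\D\subset\C$ be the unit disc and let $m$ be the normalized arc length on its boundary $\T$, which we identify with $\R/2\pi\Z$. The \emph{conjugate function} of an $X$-valued trigonometric polynomial $\gamma(\theta)=\sum_{l\geq0}(a_l\cos l\theta+b_l\sin l\theta)$ is
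\begin{align*}
\tilde\gamma(\theta):=\sum_{l\geq1}(a_l\sin l\theta-b_l\cos l\theta).
\end{align*}

\begin{theorem}[{\cite{Burkholder83,BourgainUMD}, see also \cite[Sections 1 and 2]{GMS}}]\label{Hilbert transform}
For a Banach space $X$ the following are equivalent:
\begin{compactenum}[(i)]
\item $X$ has the UMD property.
\item The Hilbert transform is bounded on $L^2(\R,X)$.
\item There is $C>0$ such that $\|\tilde\gamma\|_{L^2(\T,X)}\leq C\|\gamma\|_{L^2(\T,X)}$ for all $X$-valued trigonometric polynomials $\gamma$.
\end{compactenum}
\end{theorem}

We weaken (iii) on both sides.

\begin{theorem}\label{one point}
Let $X$ be a Banach space and $C>0$. Suppose that
\begin{align}\label{min max}
\min_\T\|\tilde\gamma\|\leq C\max_\T\|\gamma\|
\end{align}
for all $X$-valued trigonometric polynomials $\gamma$. Then $X$ has the UMD property.
\end{theorem}

Finite dimensional spaces have the UMD property, so for the rest of this section we assume that $X$ is infinite dimensional and satisfies \eqref{min max}. Put $\delta:=e^{-\pi C}$.

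A \emph{conjugate pair} consists of two functions $u,v$ from a neighbourhood of $\overline{\D}$ into a finite dimensional subspace of $X$ such that $x'\circ u+i\,x'\circ v$ is holomorphic for all $x'\in X'$. Since Taylor series converge uniformly on $\overline{\D}$, \eqref{min max} implies
\begin{align}\label{min max pairs}
\min_\T\|v\|\leq C\max_\T\|u\|
\end{align}
for every conjugate pair with $v(0)=0$.

The proof of Theorem \ref{one point} requires two lemmata. The first passes from one point to a set of positive measure. It uses the holomorphic logarithm from the construction of Kahane and Katznelson \cite{KK}, placed in a new direction of $X$.

\begin{lemma}\label{positive measure}
Let $(u,v)$ be a conjugate pair with $v(0)=0$ and $\|u\|\leq1$ on $\T$. Then $\Gamma:=\{\zeta\in\T,\|v(\zeta)\|\leq4C\}$ satisfies $m(\Gamma)\geq\delta$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. Since $\Gamma$ is closed, there is a real trigonometric polynomial $w>0$ with $w\geq1$ on $\Gamma$ and $\int w\,dm<m(\Gamma)+\varepsilon$. Let $W$ be the holomorphic polynomial with $\Real W=w$ on $\T$ and $W(0)=\int w\,dm$. Then $\Real W>0$ near $\overline{\D}$, and we define real functions $\varphi,\psi$ by
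\begin{align*}
\varphi+i\psi:=-\frac{2i}{\pi}\log\frac{W}{W(0)}.
\end{align*}
They satisfy $|\varphi|\leq1$, $\psi(0)=0$ and $|\psi|\geq\frac2\pi\log\frac1{W(0)}$ on $\Gamma$.

Let $Y\subset X$ be a finite dimensional subspace containing the values of $u$ and $v$. Choose $e\in X$ with $\|e\|=1$ whose distance from $Y$ is $1$. Then $|\psi|\leq\|v+\psi e\|$ and consequently $\|v\|\leq2\|v+\psi e\|$. By \eqref{min max pairs} for the conjugate pair $(u+\varphi e,v+\psi e)$ there is $\zeta\in\T$ with $\|v(\zeta)+\psi(\zeta)e\|\leq2C$. Hence $\zeta\in\Gamma$ and $|\psi(\zeta)|\leq2C$. It follows that $\delta\leq W(0)<m(\Gamma)+\varepsilon$.
\end{proof}

Let $(Z_t)$ be a planar Brownian motion stopped at its exit time $\tau$ from $\D$.

\begin{lemma}\label{one step}
Let $(u,v)$ be a conjugate pair, $r>0$ and $Z_0=z_0\in\D$. Let $\sigma$ be the first time at which $\|v(Z_t)-v(z_0)\|=5Cr$. Then
\begin{align*}
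\Prob\big(\sigma<\tau\textnormal{ and }\|u(Z_t)-u(z_0)\|<r\textnormal{ for all }t\leq\sigma\big)\leq1-\delta.
\end{align*}
\end{lemma}

\begin{proof}
After subtracting constants and dividing by $r$ we have $u(z_0)=v(z_0)=0$ and $r=1$. Let $\Omega$ be the component of $z_0$ in the open set $\{z\in\D,\|u(z)\|<1,\|v(z)\|<5C\}$. Since $\|u\|$ and $\|v\|$ are subharmonic, the maximum principle shows that $\Omega$ is simply connected. Let $\chi:\D\rightarrow\Omega$ be a Riemann map with $\chi(0)=z_0$.

For $0<\rho<1$ let $\tau_\rho$ be the exit time from $\chi(\rho\D)$. By conformal invariance, the law of $Z_{\tau_\rho}$ is the image of $m$ under $\chi(\rho\,\cdot)$. Lemma \ref{positive measure}, applied to $u\circ\chi(\rho\,\cdot)$ and $v\circ\chi(\rho\,\cdot)$, gives $\Prob(\|v(Z_{\tau_\rho})\|\leq4C)\geq\delta$. As $\rho\uparrow1$, the times $\tau_\rho$ increase to the exit time $\tau_\Omega$ from $\Omega$. By the continuity of the paths and the reverse Fatou lemma,
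\begin{align*}
\Prob(\|v(Z_{\tau_\Omega})\|\leq4C)\geq\delta.
\end{align*}
On the event in the statement we have $\tau_\Omega=\sigma$ and thus $\|v(Z_{\tau_\Omega})\|=5C$. This proves the claim.
\end{proof}

What remains is the good-$\lambda$ method of Burkholder and Gundy \cite{BG}. Burkholder uses it in a similar way for martingale transforms in \cite{Burkholder81}.

\begin{proof}[Proof of Theorem \ref{one point}]
Let $\gamma$ be a trigonometric polynomial. The harmonic extensions $u$ of $\gamma$ and $v$ of $\tilde\gamma$ form a conjugate pair with $v(0)=0$. Let $Z_0=0$, $u^\ast:=\sup_t\|u(Z_t)\|$ and $v^\ast:=\sup_t\|v(Z_t)\|$. Choose $k\in\N$ with $(1-\delta)^k\leq\frac18$. Given $s>0$, put $r:=s/(5Ck)$ and define
\begin{align*}
\sigma_0&:=\inf\{t\geq0,\|v(Z_t)\|>s\},\\
\sigma_{i+1}&:=\inf\{t\geq\sigma_i,\|v(Z_t)-v(Z_{\sigma_i})\|=5Cr\},
\end{align*}
where $\inf\emptyset=\infty$. Up to time $\sigma_k$ we have $\|v(Z_t)\|\leq s+5Ckr=2s$. So on the event $\{v^\ast>2s,u^\ast<r/2\}$ we have $\sigma_0<\cdots<\sigma_k<\tau$, and any two values of $u$ along the path are at distance less than $r$. We apply the strong Markov property and Lemma \ref{one step} at the times $\sigma_{k-1},\ldots,\sigma_0$ and obtain
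\begin{align*}
\Prob(v^\ast>2s,u^\ast<r/2)\leq(1-\delta)^k\Prob(\sigma_0<\tau)\leq\tfrac18\Prob(v^\ast>s).
\end{align*}
Therefore $\Prob(v^\ast>2s)\leq\frac18\Prob(v^\ast>s)+\Prob(10Cku^\ast\geq s)$. Integration against $2s\,ds$ gives
\begin{align*}
\tfrac14\E(v^\ast)^2\leq\tfrac18\E(v^\ast)^2+100C^2k^2\,\E(u^\ast)^2.
\end{align*}
The variable $v^\ast$ is bounded, $Z_\tau$ has law $m$ and $u(Z_t)$ is a martingale. Thus Doob's inequality yields
\begin{align*}
\|\tilde\gamma\|_{L^2(\T,X)}^2\leq\E(v^\ast)^2\leq800C^2k^2\,\E(u^\ast)^2\leq3200C^2k^2\|\gamma\|_{L^2(\T,X)}^2.
\end{align*}
Since $k$ depends only on $C$, Theorem \ref{Hilbert transform} completes the proof.
\end{proof}


\section{Lipschitz Maps on the Lamplighter Group}\label{lamplighter}

Before proving Theorem \ref{lamplighter theorem} we recall a standard fact about the truncated discrete Hilbert transforms
\begin{align*}
(H_nu)(j):=\sum_{0<|k|\leq n}\frac{u(j+k)}{k}\quad(j\in\Z).
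\end{align*}

\begin{lemma}\label{discrete Hilbert}
If $X$ has the UMD property, then the norms of the operators $H_n$ on $\ell^2(\Z,X)$ have a finite supremum $h$.
\end{lemma}

\begin{proof}
The Hilbert transform is bounded on $L^2(\R,X)$. As in \eqref{compression} and Lemma \ref{kernel}, its compression to the functions which are constant on the intervals $[k,k+1)$ is a convolution with kernel $\frac1{\pi k}+O(k^{-2})$. Hence the untruncated operator $H_\infty$ is bounded on $\ell^2(\Z,X)$.

For a partition of $\Z$ into intervals $J$ of $n+1$ points, the operator $\sum_J1_JH_\infty1_J$ has norm at most $\|H_\infty\|$. The average over the $n+1$ such partitions has the coefficients $(1-\frac{|k|}{n+1})\frac1k$ for $0<|k|\leq n$. These differ from the coefficients of $H_n$ by at most $2$ in $\ell^1$. Thus $\|H_n\|\leq\|H_\infty\|+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lamplighter theorem}]
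(a) Suppose that $X$ has the UMD property. Let $f$ be $1$-Lipschitz and $n\in\N$. Put $I:=\{-2n,\ldots,2n\}$ and $N:=4n+1$. We extend vectors in $\Z^I$ by zero and define $f_0(x):=f(x,0)$ for $x\in\Z^I$. A closed walk from $0$ of length $8n$ visits every point of $I$, so
\begin{align}\label{tour}
\|f_0(x)-f_0(y)\|\leq\sum_{k\in I}|x_k-y_k|+8n\quad(x,y\in\Z^I).
\end{align}
Taking integer parts coordinatewise, we define
\begin{align*}
F(z):=n^{-N}\int_{[0,n]^I}f_0(\lfloor z+u\rfloor)\,du\quad(z\in\R^I).
\end{align*}
This function is continuous, and it is a polynomial on each unit cube of the lattice. In the interior of such a cube, $nD_kF(z)$ is an average of differences of the form $f_0(x+ne_k)-f_0(x)$. Hence \eqref{tour} gives
\begin{align}\label{smoothing}
\|D_kF(z)\|\leq9\quad\textnormal{and}\quad\|F(z)-f_0(\lfloor z\rfloor)\|\leq Nn+8n\leq13n^2,
\end{align}
the first for almost all $z$ and the second for all $z$.

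For $|j|\leq n$ let $v^j:=y_n(\cdot-j)\in\Z^I$. We regard $\nabla F(z)$ as an element of $\ell^2(\Z,X)$ supported in $I$; its norm is at most $9\sqrt N$. The directional derivative $\partial_{v^j}F(z)=\sum_ky_n(k)D_{j+k}F(z)$ differs from $n^2(H_n\nabla F(z))(j)$ by at most $9n$, because of the rounding. Put $L:=13h+9$. By the Cauchy--Schwarz inequality and Lemma \ref{discrete Hilbert},
\begin{align*}
\frac1{2n+1}\sum_{|j|\leq n}\|\partial_{v^j}F(z)\|\leq9hn^2\Big(\frac{4n+1}{2n+1}\Big)^{1/2}+9n\leq Ln^2
\end{align*}
for almost all $z$. If $z\in[0,R]^I$, then the segment from $z$ to $z+v^j$ lies in $[-n^2,R+n^2]^I$. Integrating along these segments we get
\begin{align*}
\frac1{2n+1}\sum_{|j|\leq n}\int_{[0,R]^I}\|F(z+v^j)-F(z)\|\,dz\leq(R+2n^2)^NLn^2.
\end{align*}
For large $R$ the right-hand side is less than $2R^NLn^2$. So there exist $z$ and $j$ with $\|F(z+v^j)-F(z)\|\leq2Ln^2$.

Let $x:=\lfloor z\rfloor$ and $g:=(x,j)$. Then $gw_n=(x+v^j,j)$. The points $g$ and $gw_n$ are within distance $n$ of $(x,0)$ and $(x+v^j,0)$ respectively. With \eqref{smoothing} we conclude that
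\begin{align*}
\|f(gw_n)-f(g)\|\leq2n+26n^2+2Ln^2.
\end{align*}
This is \eqref{collapse} with $C=28+2L$.\\

(b) Suppose that \eqref{collapse} holds. Once more a dilation takes us from the lattice to the continuum. Let $\gamma$ be an $X$-valued trigonometric polynomial with $\max_\T\|\gamma\|\leq1$, and let $\varepsilon>0$ satisfy $\varepsilon\deg\gamma<2\pi$. The map
\begin{align}\label{linear map}
f(x,j):=\sum_{k\in\Z}x(k)\gamma(\varepsilon k)
\end{align}
is $1$-Lipschitz. For $g=(x,j)$ we have $f(gw_n)-f(g)=\sum_ky_n(k)\gamma(\varepsilon j+\varepsilon k)$. Dividing \eqref{collapse} by $n^2$ and removing the rounding, we find
\begin{align*}
\min_{\theta}\Big\|\sum_{0<|k|\leq n}\frac{\gamma(\theta+\varepsilon k)}{k}\Big\|\leq C+\frac1n.
\end{align*}
For $|t|<2\pi$ the sums $\sum_{0<|k|\leq n}e^{ikt}/k$ converge to $i(\pi\sgn t-t)$. We use this with $t=l\varepsilon$ for the finitely many frequencies $l$ of $\gamma$. It shows that the sum inside the norm converges to $-\pi\tilde\gamma(\theta)-\varepsilon\gamma'(\theta)$, uniformly in $\theta$. Hence $\min_\T\|\pi\tilde\gamma+\varepsilon\gamma'\|\leq C$. Letting $\varepsilon\rightarrow0$ we obtain \eqref{min max} with the constant $C/\pi$. By Theorem \ref{one point}, $X$ has the UMD property.
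\end{proof}

The order $n^2$ in \eqref{collapse} cannot be lowered, even for $X=\R$. To see this take $\gamma(\theta)=\sqrt2\sin(\theta+\frac\pi4)$ and $\varepsilon=\frac\pi2$ in \eqref{linear map}. Then $|\gamma(\varepsilon k)|=1$ for all $k$, so $f$ is $1$-Lipschitz, and $n^{-2}|f(gw_n)-f(g)|\rightarrow\frac\pi2$ uniformly in $g$.


\section{Test Spaces}\label{test spaces}

In this last section we construct spaces without the UMD property whose finite dimensional subspaces move away from Euclidean space arbitrarily slowly. Obtaining slow growth from $\ell^2$-sums is a familiar device, compare \cite{JS}. The summands are supplied by the following theorem. In it $L^r(Y)$ denotes the $Y$-valued $L^r$ space over two points of mass $\frac12$.

\begin{theorem}[{Qiu \cite{Qiu}}]\label{Qiu}
Let $2<q<\infty$, $Y_0:=\C$ and $Y_{k+1}:=L^2(L^q(Y_k))$. Then $\beta_2(Y_k)\rightarrow\infty$.
\end{theorem}

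We regard the $Y_k$ as real spaces. A normed space is said to satisfy $(P_\eta)$ if
\begin{align*}
\|x+y\|^2+\|x-y\|^2\leq2(1+\eta)(\|x\|^2+\|y\|^2)
\end{align*}
for all $x,y$. This condition passes to subspaces and to $\ell^2$-sums.

\begin{lemma}\label{almost Hilbert}
\begin{compactenum}[(a)]
\item For every $\eta>0$ there are finite dimensional spaces $E$ satisfying $(P_\eta)$ with $\beta_2(E)$ arbitrarily large.
\item For every $N\in\N$ there is $\eta(N)>0$ such that every space of dimension at most $N$ satisfying $(P_{\eta(N)})$ is $2$-isomorphic to a Euclidean space.
\end{compactenum}
\end{lemma}

\begin{proof}
(a) Choose $q>2$ with $2^{1-2/q}\leq1+\eta$. The inequality
\begin{align*}
(\|x+y\|^q+\|x-y\|^q)^{1/q}\leq\sqrt2\,(\|x\|^2+\|y\|^2)^{1/2}
\end{align*}
holds in $\C$. By Minkowski's inequality, used once on each side, it passes from $Y$ to $L^r(Y)$ whenever $2\leq r\leq q$. So it holds in all spaces $Y_k$ of Theorem \ref{Qiu}, and by H\"older's inequality they satisfy $(P_\eta)$.

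(b) Otherwise there are spaces of one fixed dimension which satisfy $(P_{\eta_i})$ with $\eta_i\rightarrow0$ and have Banach--Mazur distance greater than $2$ from Euclidean space. A subsequence converges in the Banach--Mazur compactum. The limit satisfies \eqref{parallelogram} and is therefore Euclidean, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{no test spaces}]
Suppose that $\mathcal{T}$ is a set of test spaces, and let $\mathcal{F}$ consist of the finite subsets of its members. For $M\in\mathcal{F}$ let $c_2(M)$ be the least distortion of an embedding of $M$ into a Hilbert space.

If $c_2$ were bounded on $\mathcal{F}$, then each member of $\mathcal{T}$ would embed with the same bound into an ultraproduct of Hilbert spaces, which is a Hilbert space. Taking a direct sum, all members of $\mathcal{T}$ would embed with uniformly bounded distortion into one Hilbert space. This is impossible since Hilbert spaces have the UMD property. Hence $c_2$ is unbounded on $\mathcal{F}$.

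We choose $M_i\in\mathcal{F}$ and finite dimensional spaces $E_i$ inductively. Let $d_i$ be the Banach--Mazur distance of the $\ell^2$-sum of $E_1,\ldots,E_{i-1}$ from Euclidean space, with $d_1:=1$. First choose $M_i$ with $c_2(M_i)\geq2id_i$. Then use Lemma \ref{almost Hilbert}(a) to choose $E_i$ with $\beta_2(E_i)\geq i$ which satisfies $(P_\eta)$ for $\eta=\min_{l\leq i}\eta(|M_l|)$. The $\ell^2$-sum $X$ of all the $E_i$ fails the UMD property.

Let $f:M_i\rightarrow X$ be an embedding. Its range lies in the $\ell^2$-sum of $E_1,\ldots,E_{i-1}$ and of a subspace $Y$ of $(\bigoplus_{l\geq i}E_l)_{\ell^2}$ with $\dim Y\leq|M_i|$. The space $Y$ satisfies $(P_{\eta(|M_i|)})$, so it is $2$-isomorphic to a Euclidean space by Lemma \ref{almost Hilbert}(b). Thus the range of $f$ lies in a subspace which is $2d_i$-isomorphic to a Euclidean space, and the distortion of $f$ is at least $c_2(M_i)/(2d_i)\geq i$. Consequently the members of $\mathcal{T}$ do not embed into $X$ with uniformly bounded distortion, although $X$ fails the UMD property. This contradicts the choice of $\mathcal{T}$.
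\end{proof}


\end{document}
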